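\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sinc}{sinc}
\def\ee{\mathbb{E}}
\def\rr{\mathbb{R}}
\def\rr{\mathbb{R}}
\def\cc{\mathbb{C}}
\def\zz{\mathbb{Z}}
\def\one{\mathbf{1}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}

\begin{document}

\title[Characteristic Polynomials of Band Matrices of Fixed Width]
{The Sine Kernel for the Characteristic Polynomial \\ of a Random Band Matrix of Fixed Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

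\begin{abstract}
We study the second-order correlation function of the characteristic polynomial of a Hermitian random band matrix whose width stays fixed while the volume tends to infinity. We prove that every microscopic limit is exactly a sine kernel, possibly of density zero, and that the density is positive in the bulk once the width exceeds a constant. This holds at all energies and in all dimensions $d$ for variances decaying like $|x|^{-d-\alpha}$ with $0<\alpha<d$. It also holds at the band centre for an orbital model with exponentially decaying variances in $d\ge3$, where we obtain a phase transition. The proofs rest on a Lee--Yang theorem for the averaged product of two characteristic polynomials and on a rigidity theorem for the heat flow.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of \textsc{Keating} and \textsc{Snaith} \cite{KS} and of \textsc{Br\'ezin} and \textsc{Hikami} \cite{BH}, the correlation functions of characteristic polynomials have served as a test of universality in random matrix theory. \textsc{G\"otze} and \textsc{K\"osters} \cite{GK} showed that the sine kernel appears in the second-order correlation function of every Hermitian Wigner matrix, and \textsc{T.~Shcherbina} \cite{Sh1} treated the higher orders. Wigner matrices, however, have no spatial structure. For the matrices which model disordered conductors, the sine kernel is expected on one side of a metal--insulator transition only (see \textsc{Fyodorov} and \textsc{Mirlin} \cite{FM}).

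Our setting is as follows. Let $S$ be a symmetric $N\times N$ matrix with non-negative entries, the \emph{variance profile}. Let $H=H_0+X$, where $H_0$ is a deterministic Hermitian matrix and $X$ is Hermitian with independent centered entries $X_{ab}$, $a\le b$, such that $\ee|X_{ab}|^2=S_{ab}$. The off-diagonal entries are circular complex Gaussian variables, and the diagonal entries may have any distribution. Put
\begin{equation}\label{def-f}
f(z,w):=\ee\big(\det(z-H)\cdot\det(w-H)\big),\qquad
R_N(\mu,\nu):=\frac{f(E+\mu/N,\,E+\nu/N)}{f(E,E)},
\end{equation}
where $E\in\rr$. Write $\sinc x:=\sin x/x$. We say that a sequence of such matrices has \emph{sine asymptotics} at $E$ if there are bounded sequences $a_N\in\rr$ and $m_N\ge0$ such that
\begin{equation}\label{sine}
\lim_{N\to\infty}\Big(R_N(\mu,\nu)-e^{a_N(\mu+\nu)}\sinc\big(m_N(\mu-\nu)\big)\Big)=0
\end{equation}
locally uniformly on $\cc^2$. If $m_N\to0$, the correlation function factorizes, which is the behaviour associated with an insulator.

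For Wigner matrices ($H_0=0$, $S_{ab}=1/N$) and $|E|<2$, the limit found in \cite{GK} corresponds to $a_N=E/2$ and $m_N=\pi\varrho(E)$, where $\varrho(E):=\frac1{2\pi}\sqrt{4-E^2}$. For one-dimensional band matrices with the profile $(1-W^2\Delta)^{-1}$, \textsc{T.~Shcherbina} \cite{Sh2} obtained the same sine kernel for $W\ge N^{1/2+\theta}$. \textsc{M.} and \textsc{T.~Shcherbina} \cite{SS} proved factorization for $1\ll W\le c\sqrt{N/\log N}$, and the crossover is described in \cite{Sh3}. Universality of the eigenvalue statistics themselves was proved by \textsc{Yau} and \textsc{Yin} \cite{YY} for $d=1$, $W\ge N^{1/2+\theta}$, and by \textsc{Dubova}, \textsc{Yang}, \textsc{Yau} and \textsc{Yin} \cite{DYYY} for $d\ge3$, $W\ge N^\theta$. In all these results the band width grows with the volume.

The aim of this paper is to prove \eqref{sine} in the thermodynamic limit, where all parameters of the model are fixed. There is then no small parameter in which to expand, and the semi-circle law is only an approximation. Call $S$ \emph{completely positive} if it is a finite sum of matrices $bb^T$, where the vectors $b$ have non-negative entries. Such matrices form a closed convex cone, which contains the non-negative diagonal matrices and the matrix $\one$ with all entries equal to $1$. Our first result is a general criterion.

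\begin{theorem}\label{thm-general}
Suppose that $S_{aa}\ge\sigma^2>0$ for all $a$ and $N$, and that $S-\kappa_NN^{-2}\one$ is completely positive for some sequence $\kappa_N\to\infty$. Then we have sine asymptotics for every choice of the matrices $H_0$ and at every sequence of energies $E=E_N$.
\end{theorem}

No assumption is made on the spectrum of $H_0$. To apply the criterion, let $\Lambda:=(\zz/L\zz)^d$, $N:=L^d$, and consider the power-law band profile
\begin{equation}\label{power}
S_{xy}:=c\sum_{k\in\zz^d}\Big(1+\frac{|x-y+Lk|^2}{W^2}\Big)^{-(d+\alpha)/2}\qquad(x,y\in\Lambda),
\end{equation}
where $c$ is chosen so that the row sums are $1$. Such models go back to \textsc{Mirlin} et al.\ \cite{Mi}, and the exponent $\alpha=d$ is predicted to be critical. For results on their eigenvectors, see \textsc{Fan}, \textsc{Yang} and \textsc{Yin} \cite{FYY}.

\begin{theorem}\label{thm-power}
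Fix $d\ge1$, $0<\alpha<d$ and $W\ge1$, let $S$ be given by \eqref{power}, and let $L\to\infty$.

{\rm(i)} Let the profile be $\varepsilon S$ plus a non-negative diagonal matrix, where $\varepsilon>0$ is fixed. Then we have sine asymptotics for every $H_0$ and at every energy.

{\rm(ii)} Let the profile be $S$, let $H_0=0$, and let $|E|<2$. There are constants $W_0$ and $C$, depending only on $d,\alpha,E$, such that for $W\ge W_0$,
\[
\limsup_{L\to\infty}\big(|a_N-E/2|+|m_N-\pi\varrho(E)|\big)\le CW^{-d}.
\]
\end{theorem}

Part (i) covers the Anderson model, at any disorder and any energy, with an arbitrarily weak long-range perturbation. For $d\ge3$, the range $\alpha<d$ includes profiles with a finite second moment.

We can also treat exponentially decaying variances, for which the hypothesis of Theorem~\ref{thm-general} fails. Let $\Delta$ be the discrete Laplacian on $\Lambda$, place $n$ orbitals at each site, so that $N=nL^d$, and put
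\begin{equation}\label{short}
S_{(x,i),(y,j)}:=n^{-1}\big((1-W^2\Delta)^{-1}\big)_{xy}\qquad(x,y\in\Lambda,\ 1\le i,j\le n).
\end{equation}
This is the $n$-orbital version of the model in \cite{DPS,Sh2,SS}. Let
\[
g_d:=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\frac{dp}{\sum_j(2-2\cos p_j)},\qquad\text{so that }g_d\le g_3=0.2527\ldots\text{ for }d\ge3.
\]

\begin{theorem}\label{thm-short}
Fix $d\ge3$, an even number $n\ge2$ and $W>0$. Let $S$ be given by \eqref{short}, let $H_0=0$, and let $L\to\infty$ through even values. Then we have sine asymptotics at $E=0$ with $a_N=0$, and
\[
1-\frac{2g_d}{nW^2}\le\liminf_{L\to\infty}m_N^2\le\limsup_{L\to\infty}m_N^2\le1+\frac2n\,.
\]
On the other hand, $m_N\to0$ if $W$ is below a positive constant depending on $d$ and $n$.
\end{theorem}

Thus the correlation function undergoes a phase transition as $W$ varies, and $W\ge1$ is already on the metallic side. Since \eqref{sine} holds for every $W$, there is no third type of limit, even at a transition point. After unfolding, all dependence on the model disappears:

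\begin{corollary}\label{cor}
In the situation of Theorem \ref{thm-power}\,(ii) with $W$ fixed and sufficiently large, or of Theorem \ref{thm-short} with $nW^2>2g_d$, we have, for $\mu,\nu\in\rr$,
\[
\lim_{L\to\infty}\frac{\ee\big(D_N(\mu)\,D_N(\nu)\big)}{\sqrt{\ee D_N(\mu)^2}\,\sqrt{\ee D_N(\nu)^2}}=\frac{\sin\pi(\mu-\nu)}{\pi(\mu-\nu)},
\]
where $D_N(\eta):=\det\big(H-E-\pi\eta/(Nm_N)\big)$.
\end{corollary}

This is immediate from \eqref{sine}, because $m_N$ is bounded away from zero.

The proofs in \cite{GK,Sh1,Sh2,SS} analyze an explicit integral, in which a large parameter is available. We argue instead from the location of the zeros. For a square matrix $M$, put $\im M:=(M-M^*)/2i$.

\begin{theorem}\label{thm-LY}
If $S$ is completely positive, then
\[
\ee\det\big(M-H\oplus(-H)\big)\ne0
\]
for every complex $2N\times2N$ matrix $M$ such that $\im M$ is positive definite. In particular, $f(z,w)\ne0$ whenever $\im z>0>\im w$.
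\end{theorem}

Adding a GUE matrix to $H$ acts on $(z-w)f(z,w)$ as a heat flow. We show that, on the microscopic scale, this flow can be undone for an arbitrarily long time without creating zeros in the region $\im z>0>\im w$. We then prove that only the sine kernels have this property.

Several ingredients have predecessors. For sums of rank-one matrices with independent random coefficients, the analogue of Theorem \ref{thm-LY} follows from a lemma of \textsc{Lieb} and \textsc{Sokal} \cite{LS}. This mechanism was used by \textsc{Kyng}, \textsc{Luh} and \textsc{Song} \cite{KLS}. Independent off-diagonal entries have rank two and need a different argument. The idea that undoing the heat flow forces zeros to be evenly spaced comes from the work of \textsc{Newman} \cite{Ne} and of \textsc{Rodgers} and \textsc{Tao} \cite{RT} on functions of one variable. In Section~4 we use characteristics, as in \textsc{von Soosten} and \textsc{Warzel} \cite{SW} and in \cite{YY}. In Section~5 we use the dual spin representation of \cite{BH,Sh2} and the infrared bound of \textsc{Fr\"ohlich}, \textsc{Simon} and \textsc{Spencer} \cite{FSS}. In that representation, \eqref{sine} says that the magnetization is uniformly distributed on a single sphere. A statement of this kind for the quantum Heisenberg ferromagnet at low temperature is given in the preprint \cite{OA}, which we do not use.

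The results have the following limitations. They concern the second-order correlation function, and not the eigenvalue statistics. We do not prove that $m_N$ converges. For the profile \eqref{short}, the cases $E\ne0$ and $n$ odd are not covered, because the dual weight is then no longer positive.

Section 2 contains some identities and the proof of Theorem \ref{thm-LY}. Theorems \ref{thm-general}, \ref{thm-power} and \ref{thm-short} are proved in Sections 3, 4 and 5. The letters $c$ and $C$ stand for positive constants which do not depend on $N$ and need not be the same in different places.

\section{Differential Identities and Zeros}

For a family $Z=(Z_a)_{1\le a\le N}$ of complex $2\times2$ matrices, put
\[
\Phi_S(Z):=\ee\det\Big(\bigoplus\nolimits_aZ_a-H\otimes I_2\Big).
\]
For $Z_a=\diag(z,w)$ this is $f(z,w)$, which we also denote by $f_S(z,w)$. This determinant and the one in Theorem \ref{thm-LY} have degree at most two in each $X_{aa}$. We may therefore assume that the diagonal entries are Gaussian as well. For a real symmetric matrix $P$, let
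\[
\cL_P:=-\frac12\sum_{a,b}P_{ab}\tr(\partial_a\partial_b),\qquad
\tr(\partial_a\partial_b):=\sum_{j,k=1}^2\frac{\partial^2}{\partial Z_a^{jk}\,\partial Z_b^{kj}}\,.
\]
For functions of two complex variables, we write $\cD:=\partial_1^2+\partial_2^2$.

\begin{lemma}\label{lem-id}
We have
\begin{align}
\Phi_S(Z)&=\exp(\cL_S)\det\Big(\bigoplus\nolimits_aZ_a-H_0\otimes I_2\Big),\label{op}\\
(z-w)f_{S+v\one}(z,w)&=\exp(-v\cD/2)\big[(z-w)f_S(z,w)\big].\label{heat}
\end{align}
If \eqref{op} is taken as the definition of $\Phi_S$ and $f_S$ for an arbitrary real symmetric matrix $S$, then \eqref{heat} holds for all such $S$ and all $v\in\rr$.
\end{lemma}

\begin{proof}
On polynomials in the entries of $H$, the Gaussian expectation acts as $\exp(\frac12\sum S_{ab}\,\partial_{H_{ab}}\partial_{H_{ba}})$, evaluated at $H_0$. The derivatives of a determinant with respect to its entries satisfy $\partial_{pq}\partial_{rs}\det=-\partial_{ps}\partial_{rq}\det$. Hence $\partial_{H_{ab}}\partial_{H_{ba}}$ acts on $\det(\bigoplus Z_a-H\otimes I_2)$ as $-\tr(\partial_a\partial_b)$. Since all these operators commute, \eqref{op} follows.

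Next, let $\chi(z):=\det(z-H)$. Then $\frac12\sum_{a,b}\partial_{H_{ab}}\partial_{H_{ba}}$ maps $\chi(z)\chi(w)$ to
\[
-\tfrac12\chi''(z)\chi(w)-\tfrac12\chi(z)\chi''(w)+\chi(z)\chi(w)\tr\big((z-H)^{-1}(w-H)^{-1}\big).
\]
By the resolvent identity, the last term is $-(\chi'(z)\chi(w)-\chi(z)\chi'(w))/(z-w)$. The whole expression therefore equals $-\frac12(z-w)^{-1}\cD[(z-w)\chi(z)\chi(w)]$, which gives \eqref{heat}.
\end{proof}

\begin{lemma}\label{lem-Lip}
If $S_{aa}\ge\sigma^2>0$ for all $a$, then $f(z,\bar z)>0$ and $|\partial_1f(z,\bar z)|\le N\sigma^{-1}f(z,\bar z)$ for all $z\in\cc$.
\end{lemma}

\begin{proof}
Let $\chi_a$ be the minor of $z-H$ without row and column $a$. Both $\chi_a$ and $\chi+X_{aa}\chi_a$ are independent of $X_{aa}$, so $\ee|\chi|^2\ge\sigma^2\,\ee|\chi_a|^2$. Positivity follows by induction on $N$. The bound follows from $\chi'=\sum_a\chi_a$ and the Cauchy--Schwarz inequality.
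\end{proof}

We turn to Theorem \ref{thm-LY}. Consider the linear span of all minors of a $2N\times2N$ matrix $M$, including the constant $1$. This finite-dimensional space is invariant under translations and differentiation, and its elements are affine along every direction of rank one. Let $\cK$ consist of $0$ and of those elements which have no zeros in $\{\im M>0\}$.

By Hurwitz's theorem, $\cK$ is closed. It is invariant under multiplication by constants, under $M\mapsto tM$ for $t>0$, and under $M\mapsto M+M_0$ for $\im M_0\ge0$. It is also invariant under the derivative $\partial_I$ in the direction of the identity. Indeed, for $0\ne\Phi\in\cK$ and $\im M>0$, the zeros of $s\mapsto\Phi(M+sI)$ lie in the lower half-plane, so $\im(\partial_I\Phi/\Phi)\le0$. By the open mapping theorem, this ratio is either constant or free of zeros.

For a Hermitian $N\times N$ matrix $Y$, put $\widehat Y:=Y\oplus(-Y)$. Fix a real diagonal matrix $B$, let $(Y_k)$ be an orthonormal basis of the Hermitian matrices for the scalar product $\tr(YY')$, and put
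\[
\cG:=\frac12\sum_k\big(\partial_{\widehat{BY_kB}}\big)^2 .
\]
This operator does not depend on the basis. The key observation is that the basis can be adapted to the polynomial.

\begin{lemma}\label{lem-boundary}
If $\Phi\in\cK$, $\Phi(0)=0$ and $\partial_I\Phi(0)=1$, then $\im\cG\Phi(0)\ge0$.
\end{lemma}

\begin{proof}
For Hermitian $M$, put $\ell(M):=\partial_M\Phi(0)$ and $Q(M):=\partial_M^2\Phi(0)$. For small real $\varepsilon$, the equation $\Phi(\varepsilon M+sI)=0$ has an analytic solution $s(\varepsilon)=-\varepsilon\ell(M)+O(\varepsilon^2)$, and $\im s(\varepsilon)\le0$. Hence $\ell(M)$ is real. If $\ell(M)=0$, then $s(\varepsilon)=-\varepsilon^2Q(M)/2+O(\varepsilon^3)$. Thus
\begin{equation}\label{Q1}
\im Q(M)\ge0\qquad\text{whenever }\ell(M)=0.
\end{equation}
We claim that also
\begin{equation}\label{Q2}
\im Q(\widehat{vv^*})\ge0\qquad\text{for all }v\in\cc^N.
\end{equation}
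The linear form $\ell=\lim_{\varepsilon\downarrow0}\Phi(\varepsilon\,\cdot\,)/\varepsilon$ belongs to $\cK$ and satisfies $\ell(I)=1$. It is therefore positive on positive definite matrices. Put $P:=vv^*\oplus0$ and $P':=0\oplus vv^*$. Then
\[
\Phi(sP+s'P')=\beta s+\beta's'+\gamma ss',\qquad\beta:=\ell(P)\ge0,\quad\beta':=\ell(P')\ge0,
\]
and $Q(\widehat{vv^*})=-2\gamma$. The sum $\beta+\beta'$ is a non-zero Hermitian form in $v$, so by continuity we may assume that it is positive. By Hurwitz's theorem, the displayed polynomial has no zeros with $\im s,\im s'>0$. Thus $-\gamma$ is not of the form $\beta/s'+\beta'/s$. These numbers fill the open lower half-plane, which proves \eqref{Q2}.

Now write $\ell(\widehat{BYB})=\tr(VY)$ with $V$ Hermitian, and let $(u_a)$ be an orthonormal eigenbasis of $V$. Choose for $(Y_k)$ the matrices
\[
u_au_a^*,\qquad(u_au_b^*+u_bu_a^*)/\sqrt2,\qquad i(u_au_b^*-u_bu_a^*)/\sqrt2\qquad(a<b).
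\]
Then \eqref{Q2} applies to the first type and \eqref{Q1} to the other two. Summation gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-LY}]
If $S=\sum_jb_jb_j^T$, then $X$ has the law of $\sum_jB_jG_jB_j$, where $B_j:=\diag(b_j)^{1/2}$ and the $G_j$ are independent GUE matrices with entries of variance $1$. Averaging over one $G_j$ is the operator $e^{\cG}$ with $B=B_j$. Since $\det(M-\widehat{H_0})\in\cK$ and $e^{\cG}$ is invertible, it suffices to show that $e^{\cG}$ preserves $\cK$.

Write $\Phi_t:=e^{t\cG}\Phi$, fix $\delta>0$, and consider the set
\[
\mathcal B:=\big\{(t,y):\ 0\le t\le1,\ y\ge\delta(1+t),\ \Phi_t(iyI)=0\text{ for some }\Phi\in\cK\setminus\{0\}\big\}.
\]
Suppose that $\mathcal B$ contains no point with first coordinate $t$. Then, by translation invariance, no $\Phi_t$ with $\Phi\in\cK\setminus\{0\}$ has a zero in $\{\im M\ge\delta(1+t)I\}$. As $\delta$ is arbitrary, it is enough to show that $\mathcal B$ is empty.

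The set $\mathcal B$ is closed, because the elements of $\cK$ of norm one form a compact set. It is also bounded. Otherwise there would be $\Phi^j$, $t_j$ and $y_j\to\infty$ such that $e^{t_j\cG/y_j^2}[\Phi^j(y_j\,\cdot\,)]$ vanishes at $iI$. After normalization, a subsequence would converge to a non-zero element of $\cK$ vanishing at $iI$, which is impossible.

Assume that $\mathcal B\ne\emptyset$. Choose $(t_0,y_0)\in\mathcal B$ with $t_0$ minimal, and a corresponding $\Phi$. Clearly $t_0>0$. Letting $t\uparrow t_0$ and using Hurwitz's theorem, we see that $\Phi_{t_0}$ has no zeros in $\{\im M>\delta(1+t_0)I\}$. Hence $y_0=\delta(1+t_0)$, and $\Psi:=\Phi_{t_0}(iy_0I+\cdot\,)$ belongs to $\cK$. The polynomial $s\mapsto\Psi(sI)$ has a zero of some finite order $k\ge1$ at $0$. Replacing $\Phi$ by a multiple of $\partial_I^{k-1}\Phi$, we may assume that $\Psi(0)=0$ and $\partial_I\Psi(0)=1$.

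For $t$ near $t_0$, the polynomial $s\mapsto\Phi_t(sI)$ then has a smooth zero $s(t)$ with $s(t_0)=iy_0$ and $s'(t_0)=-\cG\Psi(0)$. By Lemma \ref{lem-boundary}, $\im s'(t_0)\le0$. Therefore $\im s(t)>\delta(1+t)$ for $t$ slightly smaller than $t_0$, which contradicts the minimality of $t_0$.
\end{proof}

Multiplying by $\sigma_3:=\diag(1,-1)$ in each block, we obtain in particular that, for completely positive $S$,
\begin{equation}\label{tube}
\Phi_S(Z)\ne0\qquad\text{if }\im(Z_a\sigma_3)>0\text{ for all }a.
\end{equation}
We will combine this with the Borel--Carath\'eodory inequality in the following form. If $h$ is holomorphic with $\im h\le0$ on a ball with centre $\zeta_0$ in a finite-dimensional complex normed space, then
\begin{equation}\label{BC}
|h-h(\zeta_0)|\le2\,|\im h(\zeta_0)|\qquad\text{on the concentric ball of half the radius.}
\end{equation}

\section{The Proof of Theorem \ref{thm-general}}

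We will derive Theorem \ref{thm-general} from a statement about entire functions, which is needed again in Section 5. Put $\cT:=\{(\mu,\nu):\im\mu>0>\im\nu\}$. For $B>0$, let $\cC_B$ be the set of entire functions $K$ on $\cc^2$ with the following properties.
\begin{itemize}
\item[(C1)] $K(\mu,\nu)=K(\nu,\mu)$, and the kernel $K(\mu,\bar\nu)$ is positive semi-definite.
\item[(C2)] $K(\zeta,\bar\zeta)\le e^{2B|\zeta-\zeta'|}K(\zeta',\bar\zeta')$ for all $\zeta,\zeta'\in\cc$.
\item[(C3)] Either $K\equiv0$, or $K\ne0$ and $\im\partial_\mu\log K\le0$ throughout $\cT$.
\end{itemize}
By (C1), $K$ is real on $\rr^2$ and
\begin{equation}\label{CS}
|K(\mu,\nu)|^2\le K(\mu,\bar\mu)\,K(\nu,\bar\nu).
\end{equation}
Hence $|K(\mu,\nu)|\le K(0,0)e^{B(|\mu|+|\nu|)}$. The set $\cC_B$ is closed under locally uniform convergence, and its elements with $K(0,0)=1$ form a compact set.

For a symmetric function $K$ of exponential type and $s\in\rr$, define $K_s$ by
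\[
(\mu-\nu)K_s(\mu,\nu):=e^{s\cD/2}\big[(\mu-\nu)K(\mu,\nu)\big].
\]
Here $e^{s\cD/2}A(\mu,\nu)=\ee A(\mu+\sqrt s\,\xi,\nu+\sqrt s\,\xi')$ with independent standard Gaussian variables $\xi,\xi'$. The maps $K\mapsto K_s$ form a group, and they are continuous on $\cC_B$ by dominated convergence.

\begin{proposition}\label{prop}
Suppose that $K(0,0)=1$ and that $K_s\in\cC_B$ for all $s\ge0$. Then $K(\mu,\nu)=e^{a(\mu+\nu)}\sinc(m(\mu-\nu))$ for some $a\in[-B,B]$ and $m\in[0,B]$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-general}]
Fix $s\ge0$. By \eqref{heat},
\[
(R_N)_s(\mu,\nu)=f_{S-sN^{-2}\one}(E+\mu/N,\,E+\nu/N)\,/\,f_S(E,E).
\]
For large $N$, the profile $S-sN^{-2}\one$ is completely positive, and its diagonal entries are at least $\sigma^2/4$. Thus $(R_N)_s\in\cC_{2/\sigma}$. Indeed, (C1) is clear from \eqref{def-f}, and (C2) follows from Lemma \ref{lem-Lip}. Property (C3) follows from Theorem~\ref{thm-LY}, since for $\im\nu<0$ we have a polynomial in $\mu$ without zeros in the upper half-plane.

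Consequently, the sequence $(R_N)$ is relatively compact, and Proposition \ref{prop} applies to each of its limit points. This proves \eqref{sine}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
By the group property, no $K_s$ vanishes identically. On $\cT$, put
\[
A_s:=(\mu-\nu)K_s,\qquad F_s:=\log A_s,\qquad h_s:=\partial_\mu F_s.
\]
Then $\im h_s<0$ and
\begin{equation}\label{burgers}
\partial_sF=\tfrac12\big((\partial_\mu F)^2+(\partial_\nu F)^2+\cD F\big).
\end{equation}
For $\zeta=x+iy$ with $y>0$, let $G_s(\zeta):=h_s(\zeta,\bar\zeta)$. By symmetry, $\partial_\nu F_s(\zeta,\bar\zeta)=\overline{G_s(\zeta)}$. By (C2) and (C3),
\[
|G_s(\zeta)|\le B+1/(2y),\qquad-\im G_s(\zeta)\ge1/(2y).
\]
By \eqref{BC} and Cauchy's estimates, the derivatives of order $j=1,2$ of $h_s$ satisfy
\begin{equation}\label{deriv}
|\partial^jh_s(\zeta,\bar\zeta)|\le C\,|\im G_s(\zeta)|\,y^{-j}.
\end{equation}

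\smallskip
\emph{Step 1: Limits along characteristics.}
Given $s_0\ge0$ and $\zeta_0$ in the upper half-plane, let $\zeta(s)$, $s\ge s_0$, solve $\zeta'=-G_s(\zeta)$ with $\zeta(s_0)=\zeta_0$. Its imaginary part satisfies $y'=|\im G_s|\ge1/(2y)$. The solution therefore exists for all $s\ge s_0$, and $y(s)^2\ge s-s_0$. By \eqref{burgers} and \eqref{deriv},
\[
\Big|\frac d{ds}G_s(\zeta(s))\Big|=\frac12\big|\cD h_s(\zeta,\bar\zeta)\big|\le C\,\frac{y'}{y^2}\,.
\]
Hence $G_s(\zeta(s))$ converges to a limit $p(s_0,\zeta_0)$, with an error of at most $C/y(s)$. It follows that $p$ is continuous, that $\zeta(s)/s\to-p$, and that
\begin{equation}\label{Gp}
|G_s(\zeta)-p(s,\zeta)|\le C/y\qquad(s\ge0,\ y>0).
\end{equation}

\smallskip
\emph{Step 2: There is a constant $p=a-im$ with $m\ge0$ such that}
\begin{equation}\label{Gconst}
G_s(\zeta)=p+O(1/y)\qquad\text{\emph{uniformly in} }s\ge0,\ x\in\rr,\ y\ge1.
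\end{equation}
Suppose first that $p(s,\zeta)$ is real everywhere. Then $|\im G_s|\le C/y$ by \eqref{Gp}. By \eqref{deriv} and \eqref{burgers}, the derivatives of $G$ with respect to $x$, $y$ and $s$ are $O(y^{-2})$ for $y\ge1$. Join two points by a path which rises to a height $R$, crosses over in $x$ and $s$, and descends. Letting $R\to\infty$ gives $|G_s(\zeta)-G_{s'}(\zeta')|\le C/\im\zeta+C/\im\zeta'$, and \eqref{Gconst} follows.

Otherwise, we show that every non-real value of $p$ is isolated in the range of $p$. Since this range is connected, $p$ is then constant, and \eqref{Gp} gives \eqref{Gconst}.

The functions $h_\tau(\tau\mu,\tau\nu)$ take values in the lower half-plane and are bounded at $(i,-i)$. Along some sequence $\tau\to\infty$, they therefore converge locally uniformly on $\cT$ to a function $h$. We have $\im h\le0$ and $|h(\omega,\bar\omega)|\le B$. Moreover $\partial_\nu h(\omega,\bar\omega)\ge0$, because (C1) implies $\partial_\mu\partial_\nu\log K_\tau(\zeta,\bar\zeta)\ge0$ and the factor $\mu-\nu$ does not contribute in the limit. By Step 1, if $p$ is a non-real value, then $\omega:=-p$ solves
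\begin{equation}\label{fixed}
h(\omega,\bar\omega)+\omega=0.
\end{equation}
Let $h_\mu,h_\nu$ be the partial derivatives of $h$ at such a point. The Schwarz--Pick lemma for a product of two half-planes gives
\[
|h_\mu|+h_\nu\le|\im h(\omega,\bar\omega)|\,/\im\omega=1.
\]
The differential of the left-hand side of \eqref{fixed} is $v\mapsto(1+h_\mu)v+h_\nu\bar v$. If it were singular, we would have $|1+h_\mu|=h_\nu\le1-|h_\mu|$, and hence $h_\mu-h_\nu=-1$. The function $z\mapsto-h(z,2\re\omega-z)$ would then be a self-map of the upper half-plane which fixes $\omega$ with derivative $1$. It would thus be the identity. This is impossible, since it is bounded by $B$ on the vertical line through $\omega$. Hence the solutions of \eqref{fixed} are isolated, as required.

\smallskip
\emph{Step 3: The Fourier transform of $A_0$ has finite support.}
Clearly $|p|\le B$. The functions $e^{-a(\mu+\nu)+a^2s}K_s(\mu-as,\nu-as)$ form the flow of $e^{-a(\mu+\nu)}K$ and belong to $\cC_{2B}$. We may therefore assume that $a=0$.

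Put $u_s(\zeta):=\log K_s(\zeta,\bar\zeta)$, which is even in $y$ and Lipschitz in $\zeta$. For $y\ge1$, \eqref{burgers}, \eqref{deriv} and \eqref{Gconst} give
\[
\partial_yu=2m+O(1/y),\qquad\partial_xu=O(1/y),\qquad\partial_su=-m^2+O(1/y).
\]
Integrate from $(0,0)$ to $(s,\zeta)$ along a path as in Step 2, with $R=2+s+|\zeta|$. This yields $u_s(\zeta)\le-m^2s+2m|y|+C\log R$. By \eqref{CS},
\begin{equation}\label{PW}
|A_s(\mu,\nu)|\le e^{-m^2s}\,(2+s+|\mu|+|\nu|)^C\,e^{m|\im\mu|+m|\im\nu|}.
\end{equation}
By the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{Ho}, we have $A_0(\mu,\nu)=\langle\Theta,e^{i(k_1\mu+k_2\nu)}\rangle$ for a distribution $\Theta$ supported in $[-m,m]^2$. The function $A_s$ corresponds in the same way to $e^{-s|k|^2/2}\Theta$. If a test function $\varphi$ is supported in $\{|k|^2\le2m^2-2\delta\}$ with $\delta>0$, then Parseval's formula and \eqref{PW} give
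\[
|\langle\Theta,\varphi\rangle|=\big|\big\langle e^{-s|k|^2/2}\Theta,\ e^{s|k|^2/2}\varphi\big\rangle\big|\le C_\varphi\,s^Ce^{-\delta s}\to0\qquad(s\to\infty).
\]
Hence $\Theta$ is supported in the corners $(\pm m,\pm m)$. That is,
\[
A_0(\mu,\nu)=\sum_{k\in\{-m,m\}^2}e^{i(k_1\mu+k_2\nu)}P_k(\mu,\nu)
\]
with polynomials $P_k$.

\smallskip
\emph{Step 4: The case $m=0$.}
Here $K=\sum c_{ij}\mu^i\nu^j$ is a polynomial, and the matrix $(c_{ij})$ is positive semi-definite by (C1). If $l$ is the degree of $K$ in $\mu$, then $c_{ll}>0$. The generator of the flow is $\frac12\cD+(\mu-\nu)^{-1}(\partial_\mu-\partial_\nu)$, which lowers the total degree by two. If $l\ge1$, the coefficient of $(\mu\nu)^{l-1}$ in $K_s$ is therefore $c_{l-1,l-1}-ls\,c_{ll}$. This is negative for large $s$, contrary to (C1). Hence $K\equiv1$.

\smallskip
\emph{Step 5: The case $m>0$.}
Writing $\mathbf z=(\mu,\nu)$, we have
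\[
A_s(\mathbf z)=e^{-m^2s}\sum_ke^{ik\cdot\mathbf z}\,\big(e^{s\cD/2}P_k\big)(\mathbf z+isk).
\]
Let $k_*:=(-m,m)$. Suppose that $P_{k_*}$ has degree $l\ge1$, with leading homogeneous part $P^*$. Take $\mathbf z=(ism,-ism)+\sqrt s\,v$ with $v$ in a compact subset of $\cc^2$, so that $\mathbf z\in\cT$ for large $s$. For $k\ne k_*$ we have $|e^{i(k-k_*)\cdot\mathbf z}|\le e^{-2m^2s+C\sqrt s}$. Therefore
\[
s^{-l/2}\,e^{m^2s-ik_*\cdot\mathbf z}A_s(\mathbf z)\to\big(e^{\cD/2}P^*\big)(v)\qquad(s\to\infty)
\]
locally uniformly in $v$. The limit is a non-constant polynomial and so has zeros. By Hurwitz's theorem, this contradicts (C3). Thus $P_{k_*}$ is constant. Since $A_0$ is antisymmetric, we obtain
\[
K(\mu,\nu)=c_0\sinc(m(\mu-\nu))+e^{im(\mu+\nu)}Q_+(\mu,\nu)+e^{-im(\mu+\nu)}Q_-(\mu,\nu)
\]
with a constant $c_0$ and polynomials $Q_\pm$. For $\mu$ in the upper half-plane and $R\to\infty$, this formula shows that $K(R\mu,R\bar\mu)=O(R^{-1}e^{2mR\im\mu})$. Now \eqref{CS} gives $Q_-(R\mu,R\nu)=O(1/R)$ for all $\mu,\nu$ in the upper half-plane. Hence $Q_-=0$, and $Q_+=0$ by complex conjugation. Finally, $c_0=K(0,0)=1$.
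\end{proof}

\section{The Proof of Theorem \ref{thm-power}}

We first decompose the profile \eqref{power} into scales. For $r>0$, put
\[
\theta(r):=\sum_{x\in\zz^d}e^{-|x|^2/r^2},\qquad
\Gamma_r(x,y):=\theta(r)^{-1}\sum_{k\in\zz^d}e^{-|x-y+Lk|^2/r^2}.
\]
The matrix $\Gamma_r$ is symmetric, stochastic and translation invariant. Since $\theta(r)\asymp(1+r)^d$, its entries are at most $C(\theta(r)^{-1}+N^{-1})$. In this section, the constants do not depend on $W$.

\begin{lemma}\label{lem-scales}
For $L\ge W$, the matrix $S-c(W/L)^\alpha N^{-1}\one$ is completely positive. Moreover, $S=\int_0^1P_t\,dt$ for a continuous family of translation invariant, stochastic, completely positive matrices $P_t$ whose largest entries $\epsilon(t)$ satisfy
\begin{equation}\label{eps}
\int_0^1\frac{\epsilon(t)}{(\eta+1-t)^2}\,dt\le C\Big(\frac1{W^d}+\frac1{N\eta}\Big)\qquad(\eta>0).
\end{equation}
\end{lemma}

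\begin{proof}
Euler's integral for the Gamma function gives $S=\int\Gamma_r\,\omega(dr)$ with the probability measure
\[
\omega(dr)=c_W\,\theta(r)\,e^{-W^2/r^2}(W/r)^{d+\alpha}\,\frac{dr}r,\qquad c_W\asymp W^{-d}.
\]
Its tail satisfies $\omega((r,\infty))\asymp\min\{1,(W/r)^\alpha\}$. With $\gamma(\xi):=\sum_ke^{-2|\xi+Lk|^2/r^2}$, we have
\[
\Gamma_r(x,y)=c_r\int_{[0,L)^d}\gamma(x-\xi)\,\gamma(y-\xi)\,d\xi,
\]
so $\Gamma_r$ is completely positive. For $r\ge L$ we have $\max\gamma\le C\min\gamma$. Write $\gamma=\min\gamma+\widetilde\gamma$ and note that $\int\widetilde\gamma(x-\xi)\,d\xi$ does not depend on $x$. This shows that $\Gamma_r-cN^{-1}\one$ is completely positive for $r\ge L$, and the first assertion follows.

For the second, put $P_t:=\Gamma_r$, where $t=\omega((0,r])$. The term $N^{-1}$ in the bound for $\epsilon(t)$ contributes at most $C/(N\eta)$ to \eqref{eps}. The term $\theta(r)^{-1}$ contributes at most
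\[
CW^{-d}\int_0^\infty e^{-W^2/r^2}(W/r)^{d+\alpha}\big(1+(r/W)^{2\alpha}\big)\,\frac{dr}r\le CW^{-d},
\]
because $\alpha<d$.
\end{proof}

Now let $H_0=0$, and switch on the scales one after another. Let $\Phi_t$ and $f_t$ belong to the profile $\int_0^tP_{t'}\,dt'$. For $\im z>0>\im w$, put
\[
F_t(z,w):=N^{-1}\log f_t(z,w),\qquad G_t(z):=\partial_1F_t(z,\bar z).
\]
The number $G_t(z)$ is the mean of $N^{-1}\tr(z-H)^{-1}$ under the law of $H$ weighted by $|\det(z-H)|^2$. In particular, $\im G_t(z)<0$ and $|G_t(z)|\le1/\im z$. Let $G_{\rm sc}(z)$ be the solution of $G(z-G)=1$ in the lower half-plane.

\begin{lemma}\label{lem-local}
Let $|E|<2$. There are $W_0$ and $y_0$ such that, for $W\ge W_0$ and $y_0/N\le\eta\le1$,
\[
|G_1(E+i\eta)-G_{\rm sc}(E+i\eta)|\le C\delta,\qquad\delta:=W^{-d}+(N\eta)^{-1}.
\]
\end{lemma}

\begin{proof}
By \eqref{op}, $\partial_t\Phi_t=\cL_{P_t}\Phi_t$. Let $g_x(Z)$ be the $2\times2$ matrix of the derivatives of $\log\Phi_t$ with respect to $Z_x$. If all $Z_y$ equal $\diag(z,w)$, then $g_x=\diag(\partial_1F_t,\partial_2F_t)$ by translation invariance. Hence
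\begin{equation}\label{flow}
\partial_tF_t=-\tfrac12\big((\partial_1F_t)^2+(\partial_2F_t)^2\big)+\cE_t,\qquad\cE_t:=N^{-1}\cL_{P_t}\log\Phi_t .
\end{equation}
We bound $\cE_t$ by means of the zero-free region. Fix $z$ and put $\rho:=\im z$. By \eqref{tube}, $\Phi_t$ has no zeros in the ball $\max_y\|Z_y-\diag(z,\bar z)\|<\rho$. For a unit vector $v\in\cc^2$, consider the derivative of $\log\Phi_t$ in the direction $vv^*\sigma_3$ at the site $x$. Again by \eqref{tube}, its imaginary part is non-positive on this ball. At the centre, the imaginary part equals $\im G_t(z)$. By \eqref{BC} and polarization, $g_x$ differs from its value at the centre by at most $C|\im G_t(z)|$ on the ball of radius $\rho/2$.

Now apply Cauchy's estimate in a direction which moves the entry $Z_y^{jk}$ at all sites $y$ simultaneously, with suitably chosen phases. On the ball of radius $\rho/4$, this gives
\[
\sum_y\big|\tr(\partial_x\partial_y)\log\Phi_t\big|\le C\,|\im G_t(z)|/\rho,
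\]
and so $|\cE_t|\le C\epsilon(t)|\im G_t(z)|/\rho$. One more application of Cauchy's estimate yields
\begin{equation}\label{error}
|\partial_1\cE_t(z,\bar z)|\le C\,\epsilon(t)\,|\im G_t(z)|\,(\im z)^{-2}.
\end{equation}

Solve $z'(t)=G_t(z(t))$ backwards from $z(1)=E+i\eta$, and put $G(t):=G_t(z(t))$. Then $\im z(t)\ge\eta$, and \eqref{flow} gives $G'(t)=\partial_1\cE_t(z(t),\overline{z(t)})$. Choose $c_0>0$ such that $-\im G_{\rm sc}(E+i\eta)\ge4c_0$ for $0<\eta\le1$, and recall that $|G_{\rm sc}|\le1$. The quantity
\[
\vartheta(\eta):=\max_{0\le t\le1}|G(t)-G_{\rm sc}(E+i\eta)|
\]
is continuous in $\eta$. We claim that $\vartheta(\eta)\le C\delta$ if either $\eta=1$ or $\vartheta(\eta)\le2c_0$.

In both cases, $|G(t)|\le2$ and $\im z(t)\ge c(\eta+1-t)$. By \eqref{error} and \eqref{eps}, $G(t)=G(1)+O(\delta)$ for all $t$. Thus $z(0)=E+i\eta-G(1)+O(\delta)$. Since $G(0)=1/z(0)$, we obtain
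\[
G(1)\big(E+i\eta-G(1)\big)=1+O(\delta).
\]
The roots of the unperturbed equation are $G_{\rm sc}$ and $1/G_{\rm sc}$. The second has imaginary part at least $4c_0$, whereas $\im G(1)<0$. Hence $|G(1)-G_{\rm sc}|\le C\delta$, which proves the claim.

If $W_0$ and $y_0$ are large, then $C\delta\le c_0$ throughout the stated range. The lemma follows by continuity, starting from $\eta=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-power}]
We have $S_{xx}\ge cW^{-d}$. By Lemma \ref{lem-scales}, Theorem \ref{thm-general} applies with $\kappa_N=c\varepsilon W^\alpha L^{d-\alpha}$. This proves (i).

For (ii), pass to a subsequence along which $(a_N,m_N)\to(a,m)$. For fixed $y\ge y_0$, \eqref{sine} gives
\[
G_1(E+iy/N)=\partial_\mu\log R_N(iy,-iy)\to a-i\Big(m\coth(2my)-\frac1{2y}\Big),
\]
where the bracket is $0$ if $m=0$. Apply Lemma \ref{lem-local} and then let $y\to\infty$. Since $G_{\rm sc}(E+i0)=E/2-i\pi\varrho(E)$, we get $|a-E/2|+|m-\pi\varrho(E)|\le CW^{-d}$.
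\end{proof}

\section{The Proof of Theorem \ref{thm-short}}

For the profile \eqref{short}, we cannot subtract $sN^{-2}\one$ without creating negative entries. We will subtract a slowly varying kernel instead, and show by an infrared bound that the effect is asymptotically the same.

Put $J:=1-W^2\Delta$. Its eigenvalues are $J(p)=1+W^2\sum_j(2-2\cos p_j)$ for $p\in(2\pi/L)\Lambda$. Identify $Y\in\cc^4$ with the matrix $Y^0I_2+\sum_{k=1}^3Y^k\sigma_k$, where the $\sigma_k$ are the Pauli matrices. Then
\[
q(Y):=\det(iY)=(Y^1)^2+(Y^2)^2+(Y^3)^2-(Y^0)^2 .
\]
In the variables $Z_a=iY_a$ we have $\cL_P=\frac14\sum P_{ab}\nabla_a\cdot\nabla_b$, so $\exp(\cL_S)$ is a Gaussian average with covariance $S/2$. For $Y=(Y_x)_{x\in\Lambda}$, let $\Psi(Y)$ be the value of $\Phi_S$ at $Z_{(x,j)}=iY_x$. By \eqref{op},
\begin{equation}\label{dual}
\Psi(Y)=\ee\prod_{x\in\Lambda}q(Y_x+\phi_x)^n,
\end{equation}
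where $\phi:\Lambda\to\rr^4$ is Gaussian with density proportional to $e^{-n(\phi,J\phi)}$. Here $(\cdot\,,\cdot)$ denotes the standard bilinear form.

Let $Y$ be real and constant in $x$. Since $n$ is even, the weight $e^{-n(\phi,J\phi)}\prod_xq(Y+\phi_x)^n$ defines a probability measure, with expectation $\langle\,\cdot\,\rangle_Y$. Shifting $\phi$, we find for every $\chi:\Lambda\to\cc^4$ that
\begin{equation}\label{shift}
\Psi(Y+\chi)=\Psi(Y)\,\big\langle e^{2n(J\chi,\phi)-n(\chi,J\chi)}\big\rangle_Y.
\end{equation}
In particular, with $\bar\phi:=L^{-d}\sum_x\phi_x$,
\begin{equation}\label{magn}
R_N(\mu,\nu)=e^{(\mu^2+\nu^2)/2N}\,\big\langle e^{-i(\mu+\nu)\bar\phi^0-i(\mu-\nu)\bar\phi^3}\big\rangle_0 .
\end{equation}

The infrared bound of \cite{FSS} is the following statement. On a torus of even side length, consider spins with the weight $\exp(-\frac\beta2(\phi,-\Delta\phi))$ and an arbitrary common single-spin measure. Then $\langle(v,\phi^k)^2\rangle\le\beta^{-1}(v,(-\Delta)^{-1}v)$ for every component $k$ and every real $v$ with $\sum_xv_x=0$. Single-spin measures with Gaussian tails are covered by truncation. In our case this gives, for all real constant $Y$,
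\begin{equation}\label{IR}
\big\langle(v,\phi^k)^2\big\rangle_Y\le\frac1{2n}\,\big(v,(J-1)^{-1}v\big).
\end{equation}

\begin{lemma}\label{lem-ancient}
There is a constant $B$ such that $R_N\in\cC_B$, and such that every limit point $K$ of $(R_N)$ satisfies $K_s\in\cC_B$ for all $s\ge0$.
\end{lemma}

\begin{proof}
The matrix $e^{-tJ}$ is the square of a symmetric matrix with non-negative entries, so it is completely positive. Let $S^T$ be the profile obtained from \eqref{short} by replacing $J^{-1}$ with $\int_0^Te^{-tJ}dt$. For $1\le T\le\infty$, this profile is completely positive and its diagonal entries are bounded below uniformly. As in the proof of Theorem \ref{thm-general}, the functions
\[
K^T_N(\mu,\nu):=f_{S^T}(\mu/N,\nu/N)\,/\,f_S(0,0)
\]
belong to $\cC_B$ for a fixed $B$. Note that $K_N^\infty=R_N$.

Fix $s>0$ and take $T:=\log(N/s)$. The removed kernel $J^{-1}e^{-TJ}$ has the eigenvalue $s/N$ on constant functions, which corresponds to the profile $sN^{-2}\one$. Let $\psi:\Lambda\to\rr^4$ be the Gaussian field with $\sum_x\psi_x=0$ whose components are independent, with covariance $(2n)^{-1}J^{-1}e^{-TJ}$ on the functions of mean zero. By Lemma \ref{lem-id},
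\begin{equation}\label{compare}
(K_N^T)_{-s}(\mu,\nu)=\frac{f_{S^T+sN^{-2}\one}(\mu/N,\nu/N)}{f_S(0,0)}=\frac{\ee\,\Psi(Y+i\psi)}{\Psi(0)},
\end{equation}
where $iY=\diag(\mu,\nu)/N$.

Let $\mu$ and $\nu$ be purely imaginary, so that $Y$ is real. Put $U:=n(\psi,J^2(J-1)^{-1}\psi)$. Then $0\le n(\psi,J\psi)\le U$, and \eqref{IR} gives $\langle(2n(J\psi,\phi))^2\rangle_Y\le8U$. By \eqref{shift},
\[
\big|\Psi(Y+i\psi)/\Psi(Y)-1\big|\le e^U\sqrt{8U}+e^U-1 .
\]
Since $d\ge3$ and $T\to\infty$,
\[
\ee U=\frac{2s}N\sum_{p\ne0}\frac{J(p)}{J(p)-1}\,e^{-T(J(p)-1)}\to0 .
\]
As $U$ is a non-negative quadratic form in Gaussian variables, we also have $\ee e^{4U}\le(1-8\,\ee U)^{-1/2}\to1$. Thus \eqref{compare} shows that $(K^T_N)_{-s}=(1+o(1))R_N$ on $(i\rr)^2$.

Suppose that $R_N\to K$ along a subsequence. Passing to a further subsequence, we may assume that $K_N^T/K_N^T(0,0)$ converges to some $K'\in\cC_B$ with $K'(0,0)=1$. Evaluation at the origin shows that $1/K_N^T(0,0)\to\lambda:=K'_{-s}(0,0)$. Hence $K'_{-s}=\lambda K$ on $(i\rr)^2$, and therefore on $\cc^2$. Since $K'\not\equiv0$, we have $\lambda>0$, and $K_s=K'/\lambda\in\cC_B$.
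\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-short}]
Lemma \ref{lem-ancient} and Proposition \ref{prop} give \eqref{sine}. Since $H$ and $-H$ have the same correlation function, we may take $a_N=0$.

Compare the second derivatives of \eqref{sine} and \eqref{magn} at the origin. This gives $\langle(\bar\phi^0)^2\rangle_0\to0$ and $\langle(\bar\phi^3)^2\rangle_0=m_N^2/3+o(1)$. The measure is invariant under rotations of the last three components, so
\[
m_N^2=\langle|\bar\phi|^2\rangle_0+o(1).
\]
The polynomial $\prod_xq(\phi_x)^n$ is homogeneous of degree $2N$ in $4L^d$ variables. Scaling $\phi$ therefore gives the identity
\[
2n\,\langle(\phi,J\phi)\rangle_0=4L^d+2N .
\]
The mode $p=0$ contributes $2N\langle|\bar\phi|^2\rangle_0$ to the left-hand side. By \eqref{IR}, the contribution of the other modes lies between $0$ and $4\sum_{p\ne0}J(p)/(J(p)-1)$. Hence
\[
1-\frac2N\sum_{p\ne0}\frac1{J(p)-1}\le\langle|\bar\phi|^2\rangle_0\le1+\frac2n\,.
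\]
The left-hand side tends to $1-2g_d/(nW^2)$, which proves the stated bounds.

Finally, let $W$ be small, and put $b:=(1+8dW^2)^{-1}\ge\frac12$. Then $0<J^{-1}-b\le8dW^2$. In \eqref{dual}, write $\phi=\phi'+\varphi$, where the two fields are independent with covariances $b/2n$ and $(J^{-1}-b)/2n$. Integration over $\phi'$ replaces $q^n$ by the positive function $\widetilde q(v):=\ee\,q(v+\phi'_0)^n$.

All norms on the polynomials of degree at most $2n$ are equivalent. Applying this to the non-negative polynomial $q(v+\cdot\,)^n$, we see that the first and second derivatives of $\widetilde q$ at $v$ are bounded by $C_n\widetilde q(v)$, uniformly in $v$ and $b$. Thus the Hessian of $\log\widetilde q$ is bounded by a constant $C_n'$.

Consider the law of $\varphi$ weighted by $\prod_x\widetilde q(\varphi_x)$. It is even, and the Hessian of minus its log-density is at least $n/(4dW^2)-C_n'$. For small $W$ this is at least $1$. The inequality of \textsc{Brascamp} and \textsc{Lieb} \cite{BL} then bounds the variance of a linear functional by its squared norm. Hence each component of $\bar\varphi$ has mean zero and variance at most $L^{-d}$. Shifting $\varphi$ instead of $\phi$, we obtain \eqref{magn} under this law, with $\bar\varphi/(1-b)$ in place of $\bar\phi$ and with a prefactor $e^{O(1/N)}$. Therefore $R_N\to1$ on $\rr^2$, that is, $m_N\to0$.
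\end{proof}

\begin{thebibliography}{DYYY}

\bibitem[BL]{BL} H.\,J.~Brascamp, E.\,H.~Lieb: On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} \textbf{22} (1976), 366--389.

\bibitem[BH]{BH} E.~Br\'ezin, S.~Hikami: Characteristic polynomials of random matrices. \emph{Comm. Math. Phys.} \textbf{214} (2000), 111--135.

\bibitem[DPS]{DPS} M.~Disertori, H.~Pinson, T.~Spencer: Density of states for random band matrices. \emph{Comm. Math. Phys.} \textbf{232} (2002), 83--124.

\bibitem[DYYY]{DYYY} S.~Dubova, F.~Yang, H.-T.~Yau, J.~Yin: Delocalization of non-mean-field random matrices in dimensions $d\ge3$. arXiv:2507.20274.

\bibitem[FYY]{FYY} J.~Fan, F.~Yang, J.~Yin: Localization lengths of power-law random band matrices. arXiv:2604.12248.

\bibitem[FSS]{FSS} J.~Fr\"ohlich, B.~Simon, T.~Spencer: Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} \textbf{50} (1976), 79--95.

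\bibitem[FM]{FM} Y.\,V.~Fyodorov, A.\,D.~Mirlin: Scaling properties of localization in random band matrices: a $\sigma$-model approach. \emph{Phys. Rev. Lett.} \textbf{67} (1991), 2405--2409.

\bibitem[GK]{GK} F.~G\"otze, H.~K\"osters: On the second-order correlation function of the characteristic polynomial of a Hermitian Wigner matrix. \emph{Comm. Math. Phys.} \textbf{285} (2009), 1183--1205; arXiv:0803.0926.

\bibitem[H\"o]{Ho} L.~H\"ormander: \emph{The Analysis of Linear Partial Differential Operators I.} 2nd edition, Springer, 1990.

\bibitem[KS]{KS} J.\,P.~Keating, N.\,C.~Snaith: Random matrix theory and $\zeta(1/2+it)$. \emph{Comm. Math. Phys.} \textbf{214} (2000), 57--89.

\bibitem[KLS]{KLS} R.~Kyng, K.~Luh, Z.~Song: Four deviations suffice for rank 1 matrices. \emph{Adv. Math.} \textbf{375} (2020), 107366.

\bibitem[LS]{LS} E.\,H.~Lieb, A.\,D.~Sokal: A general Lee--Yang theorem for one-component and multicomponent ferromagnets. \emph{Comm. Math. Phys.} \textbf{80} (1981), 153--179.

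\bibitem[Mi]{Mi} A.\,D.~Mirlin, Y.\,V.~Fyodorov, F.-M.~Dittes, J.~Quezada, T.\,H.~Seligman: Transition from localized to extended eigenstates in the ensemble of power-law random banded matrices. \emph{Phys. Rev. E} \textbf{54} (1996), 3221--3230.

\bibitem[Ne]{Ne} C.\,M.~Newman: Fourier transforms with only real zeros. \emph{Proc. Amer. Math. Soc.} \textbf{61} (1976), 245--251.

\bibitem[OA]{OA} OpenAI: The spherical magnetization law for the three-dimensional quantum Heisenberg ferromagnet. Preprint (2026), github.com/openai/math.

\bibitem[RT]{RT} B.~Rodgers, T.~Tao: The de Bruijn--Newman constant is non-negative. \emph{Forum Math. Pi} \textbf{8} (2020), e6.

\bibitem[SS]{SS} M.~Shcherbina, T.~Shcherbina: Characteristic polynomials for 1D random band matrices from the localization side. \emph{Comm. Math. Phys.} \textbf{351} (2017), 1009--1044.

\bibitem[Sh1]{Sh1} T.~Shcherbina: On the correlation function of the characteristic polynomials of the Hermitian Wigner ensemble. \emph{Comm. Math. Phys.} \textbf{308} (2011), 1--21.

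\bibitem[Sh2]{Sh2} T.~Shcherbina: On the second mixed moment of the characteristic polynomials of 1D band matrices. \emph{Comm. Math. Phys.} \textbf{328} (2014), 45--82.

\bibitem[Sh3]{Sh3} T.~Shcherbina: Characteristic polynomials for random band matrices near the threshold. \emph{J. Stat. Phys.} \textbf{179} (2020), 920--944.

\bibitem[SW]{SW} P.~von Soosten, S.~Warzel: Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} \textbf{24} (2019).

\bibitem[YY]{YY} H.-T.~Yau, J.~Yin: Delocalization of one-dimensional random band matrices. arXiv:2501.01718.

\end{thebibliography}

\end{document}
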